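# Spectral curves and the motivic Jacquet–Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the distribution of the spectral curve of a polynomial with coefficients in a central division algebra depends only on the subgroup of the Brauer group that the algebra generates. This holds over non-archimedean local fields, and motivically over $k((t))$. It gives the motivic Jacquet–Langlands theorem of Hrushovski and Kazhdan in every degree, together with the multiplicative version that they left open. It also gives purely local proofs of the correspondence between division algebras and of its Fourier-transform form between a division algebra and $M_n$.

## 1. Introduction

Let $D,D'$ be central division algebras of degree $n\ge2$ over a non-archimedean local field. Their conjugacy classes correspond through the reduced characteristic polynomial $\chi(X)=\operatorname{Nrd}(z-X)$. The Jacquet–Langlands correspondence implies that this identifies the convolution algebras of class functions on $D^\times$ and $D'^\times$.

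Hrushovski and Kazhdan [HK] remark that such results "are purely local, but appear to be very difficult to prove using local methods in high dimensions". They developed motivic Poisson summation to obtain a version over $k((t))$, for any perfect $k$, with classes of varieties in place of numbers.

### Previous results

* The correspondence is due to Deligne–Kazhdan–Vignéras [DKV] and Rogawski [R], and to Badulescu [Ba] in positive characteristic. These proofs rest on global methods, as does Waldspurger's work on Fourier transform and transfer [W].
* Local proofs are known for $n=2$. Mieda [M] gave one for $p$-adic fields when $n$ is prime and the Hasse invariant is $1/n$.
* The motivic theorem of [HK] concerns cyclic algebras $(\ell/k,\sigma,t)$ and $(\ell/k,\sigma',t)$ of **prime** degree. It says that Fourier transforms of matching functions match. Appendix 3 of [HK] treats multiplicative convolution on the pro-unipotent part in characteristic $0$, and says that the full multiplicative statement "seems likely". I know of no later progress on either restriction.

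### The main identity

Let $A$ be a central simple algebra of degree $n$ over a field $F$. Fix $d\ge1$ and $Y\in A$ with $a=\chi(Y)$ separable. Define
$$\Phi(X_1,\dots,X_d)=\operatorname{Nrd}(z-Y-xX_1-\dots-x^dX_d).$$
This maps $A^d$ to the affine space $B$ of polynomials
$$f=z^n+f_1(x)z^{n-1}+\dots+f_n(x),\qquad \deg f_i\le di,\qquad f(0,z)=a(z).$$
Each $f$ defines a projective curve $C_f$ in the total space of $\mathcal O_{\mathbb P^1}(d)$. Let $B^\circ$ be the locus where $C_f$ is smooth. Primes denote the same objects for a second pair $(A',Y')$ with $\chi(Y')=a$. Call $A$ and $A'$ *equivalent* if they generate the same subgroup of $\operatorname{Br}F$.

When $F$ is complete and discretely valued with perfect residue field, we normalize the volume form $dX$ on $A$ so that the reduced trace form has unit discriminant in a basis of volume $1$. This is possible because $A$ splits over an unramified extension. On $A^d$ we use the product form.

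**Theorem A.** *Let $F$ be a non-archimedean local field and let $a$ be irreducible. There is a positive function $w$ on $B^\circ(F)$, independent of $A$, such that*
$$\Phi_*|dX|=w\cdot\mathbf 1_{R_A}\,|df|,\qquad R_A=\Phi(A^d)\cap B^\circ(F).$$
*The set $R_A$ depends only on the index of $A$. If $A$ is a division algebra, then $R_A=\{f:\operatorname{ind}C_f=n\}$.*

Here $\operatorname{ind}C$ is the gcd of the degrees of the closed points of $C$. For $d=1$, the polynomial $f=\Phi(X)$ determines
$$\chi(X),\qquad\chi(Y-X),\qquad\chi(X^{-1}Y),\qquad\operatorname{Trd}(XY).\tag{1}$$
Indeed, the homogeneous part of degree $n$ of $f$ is $\operatorname{Nrd}(z-xX)$. The next two polynomials are $f(-1,z)$ and $f(-z,0)/\operatorname{Nrd}X$. The coefficient of $xz^{n-2}$ is $\operatorname{Trd}X\operatorname{Trd}Y-\operatorname{Trd}(XY)$.

The classical correspondence between $D$ and $D'$ compares only the distributions of the pair $(\chi(X),\chi(X^{-1}Y))$. Theorem A compares all coefficients of $f$ at once.

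### The motivic theorems

Let $k$ be perfect, and let $D,D'$ be equivalent central division algebras of degree $n$ over $k((t))$. For example, $(\ell/k,\sigma,t)$ and $(\ell/k,\sigma',t)$ are equivalent for any cyclic extension $\ell/k$ and any generators $\sigma,\sigma'$ of its Galois group. Call a perfect field $K\supset k$ *admissible* if $D_K=D\otimes K((t))$ is a division algebra.

For a $K$-variety $S$, let $\mathcal M(S)$ be the Grothendieck ring of $S$-varieties with exponentials $[U,h:U\to\mathbb A^1]$, with $\mathbb L=[\mathbb A^1]$ inverted. An element $\xi\in\mathcal M(S)$ has values $\xi(p)$ at points and a sum $\sum_S\xi\in\mathcal M(K)$. Let $I_K\subset\mathcal M(K)$, for $K$ admissible, be the smallest family of ideals that is stable under field extension and satisfies:

* **(R1)** If $\xi(p)\in I_{K'}$ for all admissible $K'\supset K$ and all $p\in S(K')$, then $\sum_S\xi\in I_K$.
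* **(R2)** If $G$ is a smooth algebraic group over $K$ and $[G]\xi\in I_K$, then $\xi\in I_K$.

Put $\mathcal K_K=\mathcal M(K)/I_K$. Both rules hold in the ring of [HK, §2], where identities are checked pointwise, sets without admissible points vanish, and groups are inverted. So in their setting $\mathcal K_K$ maps to their ring.

In characteristic $0$, the symbol $\doteq$ means equality in $\mathcal K_K$. In positive characteristic it means equality in the dimensional completion: for every $i$, the difference is a combination of classes $[U,h]\mathbb L^{-j}$ with $\dim U-j\le-i$.

Let $\mathcal O$ be the valuation ring of $D$. A *test function* on $D_K^d$ is an element $\varphi\in\mathcal M(t^{-N}\mathcal O^d/t^N\mathcal O^d)$, the quotient being viewed as an affine space over $K$. Write $dX=t^\nu du_1\cdots du_r$, up to a unit, in a basis of $\mathcal O^d$, where $r=dn^2$. Then $\int\varphi=\mathbb L^{-\nu-rN}\sum\varphi$.

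**Theorem B.** *Let $Y\in D_K$ and $Y'\in D'_K$ have the same separable characteristic polynomial. Let $\varphi,\varphi'$ be test functions on $D_K^d$ and $(D'_K)^d$. Suppose that $\varphi(X)=\varphi'(X')$ in $\mathcal K_{K'}$ whenever $X,X'$ are defined over an admissible $K'\supset K$ and $\Phi(X)=\Phi'(X')$. Then $\int\varphi\doteq\int\varphi'$.*

As in [HK], test functions $\phi$ on $D$ and $\phi'$ on $D'$ *match* if, over every admissible field, $\chi(X)=\chi(X')$ implies $\phi(X)=\phi'(X')$. Let $\psi(c)=[\mathrm{pt},\operatorname{res}(c\,dt)]$, and put
$$\hat\phi(Y)=\int\phi(X)\psi(\operatorname{Trd}XY),\qquad(\phi_1*\phi_2)(Y)=\int\phi_1(X)\phi_2(Y-X),$$
$$(\phi_1\star\phi_2)(Y)=\int\phi_1(X)\phi_2(X^{-1}Y)\,\mathbb L^{n\,v(\operatorname{Nrd}X)}.$$
For $\star$, the functions are supported on finitely many cosets of $\mathcal O^\times$ in $D^\times$.

**Theorem C (motivic Jacquet–Langlands).** *In every degree, the Fourier transform, additive convolution and multiplicative convolution take matching functions to matching functions, with equality in the sense of $\doteq$.*

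Theorems A, B and C are the new statements. The method also gives local proofs of two classical results.

**Corollary D.** *Let $D,D'$ be central division algebras of degree $n$ over a non-archimedean local field. There is a bijection between the irreducible smooth representations of $D^\times$ and of $D'^\times$ that preserves characters.*

**Theorem E.** *Let $D$ be as in Corollary D, with centre $F$, and let $\psi$ be a nontrivial character of $F$. Let $Y\in D$ and $Y_0\in M_n(F)$ have the same separable characteristic polynomial. Let $h$ be a bounded measurable function of compact support on the monic polynomials of degree $n$, and $U$ a compact open neighbourhood of $0$ in $M_n(F)$. For all sufficiently small $\epsilon\in F^\times$,*
$$\int_Dh(\chi(X))\psi(\operatorname{Trd}XY)\,dX=(-1)^{n-1}\int_{\epsilon^{-1}U}h(\chi(X))\psi(\operatorname{tr}XY_0)\,dX.$$

Theorem E says that the Fourier transform commutes with transfer between $D$ and $M_n$. Corollary D and [M] together give a local proof of the full correspondence in prime degree over $p$-adic fields. I do not obtain the character identity between $D^\times$ and $GL_n$ for composite $n$.

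**Sources of ideas.** The description of matrix polynomials by Jacobians is classical; see Beauville [Be], and Van den Bergh [V] for its link with division algebras. Integration along Hitchin fibres over a local field comes from Groechenig–Wyss–Ziegler [GWZ]; see also Carocci–Orecchia–Wyss [COW]. The cancellation in Step 3 of §4 is adapted from [HK, §2.1].

## 2. The fibres of $\Phi$

In this section $F$ is any infinite field.

Equivalent algebras have the same index over every extension of $F$. In a division algebra $D$, the polynomial $\chi(X)$ is a power of the minimal polynomial. A field $E$ embeds in $D$ exactly when $\operatorname{ind}(D\otimes E)=n/[E:F]$. Together with Skolem–Noether, this gives for equivalent division algebras:
$$\chi(D)=\chi(D'),\quad\text{and the fibres of }\chi\text{ are the conjugacy classes.}\tag{2}$$

Put $b=\dim B=dn(n+1)/2$ and $q=r-b=dn(n-1)/2$. The open set $B^\circ$ is nonempty. Indeed, every $C_f$ is smooth over $x=0$, and being singular at any other point of the surface imposes three independent conditions on $f$.

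Let $f\in B^\circ(F)$, let $C=C_f$, and let $\pi:C\to\mathbb P^1$ be the projection. Since $\pi_*\mathcal O_C=\bigoplus_{0\le i<n}\mathcal O(-di)$, the curve is geometrically connected of genus $g=q-n+1$. The divisor $H=\pi^{-1}(0)$ is $\operatorname{Spec}E$, where $E=F[z]/(a)$.

Let $\operatorname{Pic}_{C,H}$ be the group scheme of line bundles on $C$ trivialized along $H$. There is an exact sequence
$$1\to T\to\operatorname{Pic}_{C,H}\to\operatorname{Pic}_C\to1,\qquad T=(\operatorname{Res}_{E/F}\mathbb G_m)/\mathbb G_m.\tag{3}$$
The degree-zero part $J=J_f$ of $\operatorname{Pic}_{C,H}$ is a semi-abelian variety of dimension $q$. It does not depend on $A$.

**Proposition 1.**

1. *$\Phi$ is smooth along $Z_f=\Phi^{-1}(f)$, and $Z_f$ is a dense open subset of a $J$-torsor $P_f$.*
2. *The form $\omega_f=dX/df$ on $Z_f$ extends to an invariant form on $P_f$, and so corresponds to an invariant form $\eta_f$ on $J$. With the normalization of §1, $\eta_f/\eta'_f$ is a unit.*
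3. *If $A$ and $A'$ are equivalent, then $P_f(F)\ne\emptyset$ if and only if $P'_f(F)\ne\emptyset$.*
4. *If $A$ is a division algebra, then $Z_f(F)=P_f(F)$. This set is nonempty if and only if $F(C)$ splits $A$.*

*Proof.* (1) First let $A=\operatorname{End}_F(E)$, with $Y$ multiplication by $z$. A point of $Z_f$ gives a map $Y+\sum x^iX_i:E\otimes\mathcal O\to E\otimes\mathcal O(d)$. By Cayley–Hamilton, this identifies $E\otimes\mathcal O$ with $\pi_*L$ for a sheaf $L$ on $C$. The sheaf $L$ is torsion-free of rank one, hence invertible. It has degree $g-1+n$, and $L|_H=E$.

Conversely, let $L$ have this degree and be trivialized along $H$, and suppose $H^0(L(-H))=0$. Then $\pi_*L$ is trivial, and the trivialization identifies it with $E\otimes\mathcal O$. Multiplication by $z$ gives a point of $Z_f$.

Both constructions work in families. So the scheme $Z_f$ is the open subset of $P^0=\operatorname{Pic}^{g-1+n}_{C,H}$ where $L(-H)$ lies outside the theta divisor $\Theta\subset\operatorname{Pic}_C^{g-1}$. It is smooth of dimension $r-b$, so $\Phi$ is smooth along it.

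A general pair $(A,Y)$ is a form of the split pair, whose automorphism group is $T$. It is therefore the twist by a cocycle with class $\alpha\in H^1(F,T)$. Conjugation by $T$ on $Z_f$ changes the trivialization, so it is translation by $T\subset J$. Twisting gives a torsor $P_f\supset Z_f$ with
$$[P_f]=[P^0]+\iota(\alpha)\in H^1(F,J),$$
where $\iota$ is induced by the inclusion.

(2) Work over $\bar F$. Conjugation preserves $dX$ and $\Phi$. So the ratio of $\omega_f$ to a nonzero invariant form descends to a unit on $\operatorname{Pic}_C^{g-1}\setminus\Theta$. If $g=0$, this space is a point. Otherwise $\Theta$ is irreducible, so the divisor of the unit is a multiple of $\Theta$. On a projective variety this forces the unit to be constant.

The isomorphisms with the split pair give an isomorphism $(A,Y)\cong(A',Y')$ over $\bar F$, and a $J$-equivariant isomorphism $P_f\cong P'_f$. The first preserves the reduced trace form. It therefore carries $dX$ to $c\,dX'$, where $c^2$ is a ratio of discriminants and hence a unit.

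(3) By Hilbert 90, the homomorphism $H^1(F,T)\to\operatorname{Br}F$ is injective. It sends $\alpha$ to $[A]$, up to a fixed sign. Hence $\alpha'=m\alpha$ with $m$ prime to the order of $\alpha$, and we may take $m$ odd.

The line bundle $\Omega^1_C(2H)$ has degree $2(g-1+n)$, so $2[P^0]=0$. Thus $[P'_f]=m[P_f]$. The claim follows by symmetry.

(4) Let $\mathbf P\supset P_f$ be the twist of all of $\operatorname{Pic}_{C,H}$ by the same cocycle. A point of $\mathbf P(F)$ gives a line bundle $L$ over $F^{\rm sep}$, trivialized along $H$. Write $\pi_*L=\bigoplus\mathcal O(a_i)$. The summands of largest degree span a canonical subbundle. Let $V\subset E\otimes F^{\rm sep}$ be its fibre at $0$.

The endomorphisms with image in $V$ form a nonzero right ideal, stable under the twisted Galois action. This ideal descends to $A$, so it is the whole algebra. Hence all the $a_i$ are equal. For a point of $P_f(F)$ they are then zero, which proves $Z_f(F)=P_f(F)$. Any other point of $\mathbf P(F)$ is moved into $P_f(F)$ by a power of $\mathcal O(H)$.

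By (3), $\mathbf P(F)\ne\emptyset$ exactly when $\alpha$ is in the image of $\operatorname{Pic}_C(F)\to H^1(F,T)\subset\operatorname{Br}F$. This map is the usual obstruction to descending a line bundle. Its image is the kernel of $\operatorname{Br}F\to\operatorname{Br}F(C)$. ∎

## 3. Local fields

**Proof of Theorem A.** Since $E$ is a field, $T$ is anisotropic and $J_f(F)$ is compact. Put $w(f)=\int_{J_f(F)}|\eta_f|$. By Proposition 1(2), this does not depend on $A$.

The complement of $\Phi^{-1}(B^\circ)$ has measure zero. Integration along the fibres shows that $\Phi_*|dX|$ has density
$$\int_{Z_f(F)}|\omega_f|=\int_{P_f(F)}|\omega_f|.$$
This equals $w(f)$ if $P_f(F)\neq\emptyset$, and $0$ otherwise. Algebras of the same index over $F$ are equivalent, so Proposition 1(3) gives the second assertion.

By the theorem of Roquette and Lichtenbaum ([Li]; see [Sa, §9] in positive characteristic), the kernel of $\operatorname{Br}F\to\operatorname{Br}F(C)$ has order $\operatorname{ind}C$. Since $\operatorname{ind}C$ divides $n$, Proposition 1(4) gives the last assertion. ∎

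**Proof of Corollary D.** The map $\chi$ is continuous and proper on $D$ and on $D'$. By (2), it identifies their locally constant class functions.

Let $\varpi$ be a uniformizer of $F$, and consider the profinite groups $\Gamma=D^\times/\varpi^{\mathbb Z}$ and $\Gamma'=D'^\times/\varpi^{\mathbb Z}$. Integration over $\Gamma$ is integration against $|\operatorname{Nrd}X|^{-n}dX$ over the set $0\le v(\operatorname{Nrd}X)<n$. By Theorem A and (1), the two groups have the same volume. For the same reason, convolutions of corresponding class functions agree at elements with separable $\chi$, and hence everywhere by continuity.

So the identification is an isomorphism of convolution algebras. It matches the primitive idempotents $(\dim\rho)\operatorname{tr}\rho/\operatorname{vol}\Gamma$, where $\rho$ runs over the irreducible representations. Evaluation at $1$ shows that dimensions agree, so characters agree. Finally, every irreducible smooth representation of $D^\times$ is a twist of one of $\Gamma$ by a complex power of $|\operatorname{Nrd}|$. ∎

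## 4. Proof of Theorem B

Let $s$ be a uniformizer of $\mathcal O$, and put $\bar D=\mathcal O/s\mathcal O$. The algebra $\bar D\otimes_kK$ is semisimple, and idempotents lift. So $K$ is admissible exactly when $\bar D\otimes_kK$ is a division ring. In that case $\mathcal O_K=\mathcal O\otimes K[[t]]$ is the valuation ring of $D_K$, with uniformizer $s$.

We use two standard results.

**Motivic volume** [LS, §§2.7, 3, 4]. Let $\mathcal X$ be a smooth, quasi-compact, separated rigid space of dimension $q$ over $K((t))$, with a volume form $\omega$. The integral of $\mathbb L^{-\operatorname{ord}\omega}$ over the arcs of a formal model is a finite sum that does not depend on the model. We write it $\int_{\mathcal X}|\omega|$. Every model is dominated by a weak Néron model. On a weak Néron model the integral is $\mathbb L^{-q}\sum_V[V]\mathbb L^{-\operatorname{ord}_V\omega}$, summed over the components $V$ of the special fibre.

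**Néron models** [BLR, §§10.1–10.2], [HN, §3]. A semi-abelian variety over $K((t))$ has a Néron model $\mathcal J$, locally of finite type. Its formation commutes with $K[[t]]\to K'[[t]]$. Its geometric component group is finitely generated, so the torsion components define an open subgroup scheme $\mathcal J^{\rm b}$ of finite type.

Multiplying all variables by a power of $t$, we may assume that $Y,Y'$ are integral and that $\varphi,\varphi'$ are supported on integral points. Then $\Phi$ and $\Phi'$ are polynomial maps $\mathbb A^r\to B$ over $K[[t]]$. Choose a nonzero polynomial $\Delta$ on $B$, with coefficients in $K[[t]]$, that vanishes outside $B^\circ$. We first prove that, for each $m\ge0$,
$$\int_{v(\Delta\circ\Phi)=m}\varphi=\int_{v(\Delta\circ\Phi')=m}\varphi'\qquad\text{in }\mathcal K_K.\tag{4}$$

Let $j(X)$ be the least valuation of a $b\times b$ minor of $d\Phi$ at $X$. By Proposition 1(1) and the Nullstellensatz, the ideal of these minors contains $t^\alpha(\Delta\circ\Phi)^\beta$ for some $\alpha,\beta$. So there is an integer $e$ that bounds $j$ on the domains of both integrals in (4).

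Choose $N>\max(e,m)$ such that $\varphi,\varphi'$ are defined modulo $t^N$, and put $M=N+e$. Let $\bar f$ be a point of $B$ modulo $t^M$ with $v(\Delta(\bar f))=m$. It is defined over an admissible field, which we rename $K$. Let $S,S'$ be the fibres over $\bar f$ of $\Phi,\Phi'$ modulo $t^M$. By (R1), identity (4) will follow from
$$\mathbb L^{-\nu}\sum_S\varphi=\mathbb L^{-\nu'}\sum_{S'}\varphi'.\tag{5}$$
Lift $\bar f$ to $f\in B(K[[t]])$. Then $\Delta(f)\ne0$, so $C_f$ is smooth.

### Step 1. From congruences to the exact fibre

Let $X_0$ be an integral point with $j=j(X_0)\le e$. Put $d\Phi(X_0)$ in Smith normal form, with elementary divisors $t^{j_i}$, so that $\sum j_i=j$. In the resulting coordinates, Taylor's formula gives
$$\Phi_i(X_0+t^Nu)=\Phi_i(X_0)+t^{N+j_i}\bigl(u_i+tQ_i(u)\bigr),\qquad1\le i\le b,\tag{6}$$
where the $Q_i$ are integral polynomials. Replacing $u_i$ by $u_i+tQ_i(u)$ for $i\le b$ is an automorphism modulo every power of $t$.

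Hence the following conditions on the ball $X_0+t^N\mathcal O^d$ are equivalent:

* it meets $S$;
* $\Phi_i(X_0)\equiv f^{(i)}\pmod{t^{N+j_i}}$ for all $i$, where $f^{(i)}$ is the $i$-th coordinate of $f$;
* it contains an exact solution of $\Phi=f$, defined over the same field as $X_0$.

When they hold, the part of $S$ in the ball is an affine space of dimension $re-\sum(e-j_i)=qe+j$.

Let $\Sigma_{j,N}$ be the constructible set of classes modulo $t^N$ of exact solutions with $j(X)=j$. By (R1),
$$\mathbb L^{-qM}[S]=\sum_j\mathbb L^j\,\mathbb L^{-qN}[\Sigma_{j,N}].$$
Formula (6) also shows that $\Sigma_{j,N'+1}\to\Sigma_{j,N'}$ has fibres $\mathbb A^q$ for all $N'\ge N$. So $\mathbb L^{-qN}[\Sigma_{j,N}]$ is the motivic measure of the set of exact solutions with $j(X)=j$. On that set, $du/df$ has order $-j$. Therefore
$$\mathbb L^{-\nu-qM}[S]=\int_{\mathcal X_1}|\omega_f|,\tag{7}$$
where $\mathcal X_1$ is the part of $Z_f^{\rm rig}$ in the closed unit polydisc. The same holds for $S'$.

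### Step 2. Comparison with a group

Let $\mathcal J$ be the Néron model of $J_f$, and let $G$ be the special fibre of $\mathcal J^{\rm b}$. Put $c=qM-q-\operatorname{ord}_{\mathcal J}\eta_f$. By Proposition 1(2), $\eta'_f$ gives the same integer.

**Claim.** *If $S$ or $S'$ has a point over an admissible $K'\supset K$, then*
$$\mathbb L^{-\nu}[S]=\mathbb L^c[G]=\mathbb L^{-\nu'}[S']\qquad\text{in }\mathcal K_{K'}.$$

By Step 1 and Proposition 1(3), both $P_f$ and $P'_f$ have points over $K'((t))$. By symmetry it suffices to treat $S$. Use a point to identify $P_f$ with $J_f$ over $K'((t))$, so that $\omega_f$ becomes $\eta_f$. Let $K''\supset K'$ be admissible.

Every solution of $\Phi(X)=f$ in $D_{K''}^d$ is integral. Otherwise, for some $i>0$, the element $y=s^i(Y+\sum x^lX_l)$ lies in $\mathcal O_{K''}[x]$ and is nonzero modulo $s$. Since $(\bar D\otimes K'')[x]$ is a domain, left multiplication by $y$ is injective on $(\mathcal O_{K''}/t)[x]$. Its determinant $(\operatorname{Nrd}y)^n$ is then nonzero modulo $t$. But $\operatorname{Nrd}y=\pm(\operatorname{Nrd}s)^if(x,0)$ is divisible by $t$, a contradiction.

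With Proposition 1(4), this gives
$$\mathcal X_1\bigl(K''((t))\bigr)=J_f\bigl(K''((t))\bigr).$$
Apply the Néron mapping property to a smoothening of the $K''[[t]]$-scheme $\{\Phi=f\}$, which is of finite type. It shows that these points meet only finitely many components of $\mathcal J$. They form a group, so they meet only torsion components.

Let $\mathcal X_2\subset J_f^{\rm rig}$ be the generic fibre of the formal completion of $\mathcal J^{\rm b}$. We have shown that the quasi-compact open sets $\mathcal X_1$ and $\mathcal X_2$ have the same $K''((t))$-points for every admissible $K''\supset K'$.

Choose a formal model of $\mathcal X_1\cup\mathcal X_2$ in which both sets come from formal open subsets [BL, §4]. Dominate it by a weak Néron model. The preimages of the two open subsets are weak Néron models of $\mathcal X_1$ and $\mathcal X_2$. Points of a smooth special fibre lift, so the special fibres of these two models have the same admissible points. By (R1),
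$$\int_{\mathcal X_1}|\eta_f|=\int_{\mathcal X_2}|\eta_f|=\mathbb L^{-q-\operatorname{ord}\eta_f}[G].$$
Together with (7), this proves the Claim.

### Step 3. Cancellation

Let $(X,X')$ be a point of $S\times S'$ over an admissible field. By Step 1, $X$ and $X'$ are congruent modulo $t^N$ to exact solutions of $\Phi=f$ and $\Phi'=f$ over that field. Hence $\varphi(X)=\varphi'(X')$.

Apply (R1) three times, over $S$, over $S\times S'$, and over $S'$:
$$\mathbb L^{c-\nu}[G]\sum_S\varphi=\mathbb L^{-\nu-\nu'}\sum_{S\times S'}\varphi(X)=\mathbb L^{-\nu-\nu'}\sum_{S\times S'}\varphi'(X')=\mathbb L^{c-\nu'}[G]\sum_{S'}\varphi'.$$
The outer equalities use the Claim. Rule (R2) now gives (5), and so (4).

### Step 4. Summation over $m$

By (4), for every $m$ the difference $\int\varphi-\int\varphi'$ equals the difference of the integrals over $v(\Delta\circ\Phi)\ge m$ and $v(\Delta\circ\Phi')\ge m$. The two polynomials are nonzero, so the codimensions of these sets tend to infinity [LS, §3.3]. This proves Theorem B in positive characteristic.

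In characteristic $0$ we avoid the completion as follows. Each $\mathbb L^\alpha-1$ divides $[GL_\alpha]$, so by (R2) it is not a zero divisor in $\mathcal K_K$. We may therefore invert these elements.

**Lemma 2.** *Suppose $\operatorname{char}K=0$. Let $\gamma\ne0$ be a polynomial in $r$ variables over $K[[t]]$, and let $\varphi$ be a test function on $K[[t]]^r$. Then*
$$Z(\lambda)=\sum_m\lambda^m\int_{v(\gamma)=m}\varphi$$
*is a polynomial divided by a product of factors $1-\mathbb L^{-\alpha}\lambda^\beta$ with $\alpha,\beta\ge1$. Moreover $Z(1)=\int\varphi$.*

By (4), the series for $(\Delta\circ\Phi,\varphi)$ and $(\Delta\circ\Phi',\varphi')$ coincide. So the lemma completes the proof of Theorem B.

*Proof.* We follow Denef and Loeser [DL]. Suppose $\varphi$ is defined modulo $t^N$. By noetherian induction, we may restrict $\varphi$ to an integral affine subvariety $W$ of the space of points modulo $t^N$, and we may shrink $W$.

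Substitute $u=w+t^Ny$, where $w$ is the tautological polynomial of degree $<N$ in $t$. Then $\gamma$ becomes a nonzero polynomial in $y$ over the excellent discrete valuation ring $(K[W]\otimes_KK[[t]])_{(t)}$. By Hironaka [Hi], a sequence of blow-ups makes $t\gamma$ a strict normal crossings divisor. The centres are regular, lie over $\gamma=0$, and have normal crossings with the special fibre and the earlier exceptional divisors.

At each stage keep only the smooth locus, which contains all arcs. Its special fibre is covered by finitely many charts with étale coordinates $y_i$ in which:

* the Jacobian of the map to $\mathbb A^r$ is a unit times $t^{\kappa_0}\prod y_i^{\kappa_i}$;
* the next centre is cut out by some of the functions $t,y_1,\dots,y_r$;
* at the last stage, $\gamma$ is a unit times $t^{\beta_0}\prod y_i^{\beta_i}$.

These data spread out. After shrinking $W$, they specialize to data of the same kind over $K'[[t]]$ for every $w\in W(K')$.

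Fix such a $w$. For a point $p$ of a special fibre, put
$$\operatorname{vol}(p)=\mathbb L^{-r-\kappa_0}\prod_{y_i(p)=0}\frac{\mathbb L-1}{\mathbb L^{\kappa_i+1}-1}.$$
This is the sum of the geometric series for the Jacobian-weighted volume of the arcs centred at $p$.

The sum of $\operatorname{vol}$ over the points above $p$ at the next stage equals $\operatorname{vol}(p)$. Indeed, the fibre is a union of split tori on which $\operatorname{vol}$ is constant, so this is an identity of rational functions of $\mathbb L$. It holds when $\mathbb L$ is any prime power, by the ordinary change of variables formula over a local field. Hence $\sum_p\operatorname{vol}(p)=1$ at every stage.

The Jacobian has bounded order on each set $v(\gamma)=m$, so the motivic change of variables formula applies there without completion. At the last stage it shows that the series of the ball $w$ is $\mathbb L^{-rN}$ times
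$$\sum_p\mathbb L^{-r-\kappa_0}\lambda^{\beta_0}\prod_{y_i(p)=0}\frac{(\mathbb L-1)\mathbb L^{-\kappa_i-1}\lambda^{\beta_i}}{1-\mathbb L^{-\kappa_i-1}\lambda^{\beta_i}}.$$
A factor with $\beta_i=0$ has $\kappa_i=0$ and equals $1$. Only finitely many exponents occur as $w$ varies. At $\lambda=1$ the displayed sum is $\sum_p\operatorname{vol}(p)=1$. Multiplying by $\varphi(w)$ and summing over $W$ proves the lemma. ∎

## 5. Proof of Theorem C

Let $\Psi$ be one of $\hat\phi$, $\phi_1*\phi_2$, $\phi_1\star\phi_2$, and let $\Psi'$ be its counterpart. Let $K$ be admissible, and let $Y\in D_K$ and $Y'\in D'_K$ satisfy $\chi(Y)=\chi(Y')$.

Suppose this polynomial is separable. By (1), the integrands defining $\Psi(Y)$ and $\Psi'(Y')$ satisfy the hypothesis of Theorem B with $d=1$. Hence $\Psi(Y)\doteq\Psi'(Y')$.

For the general case, note that matching functions are conjugation invariant by (2). Conjugation acts linearly on each $t^{-N}\mathcal O_K/t^N\mathcal O_K$, so $\Psi$ and $\Psi'$ are conjugation invariant. They are also locally constant.

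Choose $Y_i\to Y$ in $D_K$ with $\chi(Y_i)$ separable. By (2), choose $Y'_i\in D'_K$ with $\chi(Y'_i)=\chi(Y_i)$. It suffices to show that, for each $N$, infinitely many $Y'_i$ are conjugate to $Y'$ modulo $t^N\mathcal O'_K$. For then, with $N$ and $i$ large,
$$\Psi(Y)=\Psi(Y_i)\doteq\Psi'(Y'_i)=\Psi'(Y').$$

The $Y'_i$ are bounded, so after scaling we may assume that they and $Y'$ are integral. Let $K^*$ be a nonprincipal ultrapower of $K$. It is admissible, because $\bar D\otimes K^*$ is a division ring by Łoś's theorem. Taken coefficient by coefficient, the sequence $(Y'_i)$ defines $Y'_*\in\mathcal O'_{K^*}$ with $\chi(Y'_*)=\chi(Y')$.

By (2), $uY'_*u^{-1}=s'^{\,j}Y's'^{-j}$ for some unit $u$ and integer $j$. Modulo $t^N$, the existence of such a $u$ is a first-order condition. Łoś's theorem gives it for infinitely many $i$. ∎

## 6. Proof of Theorem E

Take $d=1$, and identify $(M_n(F),Y_0)$ with $(\operatorname{End}_FE,z)$. The polynomial $a$ is irreducible, so $C_f$ is integral for every $f\in B(F)$. We express the distribution for $D$ through moduli spaces of vector bundles, and then apply stationary phase.

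For $e\in\mathbb Z$, let $\mathcal P^e$ classify triples $(\mathcal E,\theta,\tau)$, where:

* $\mathcal E$ is a vector bundle on $\mathbb P^1$ of rank $n$ and degree $e+1-g-n$;
* $\theta:\mathcal E\to\mathcal E(1)$ is a morphism;
* $\tau$ identifies the fibre of $(\mathcal E,\theta)$ at $0$ with $(E,Y_0)$.

The characteristic polynomial maps $\mathcal P^e$ to $B$. A point over $f$ is a torsion-free rank one sheaf on $C_f$, trivialized along $H$. For $f\in B^\circ$ the fibre is $\operatorname{Pic}^e_{C_f,H}$. We shall use the following fact.

$(*)$ *An endomorphism of $\mathcal E$ that commutes with $\theta$ and vanishes at $0$ is zero.*

Indeed, its characteristic polynomial is constant, so it is nilpotent. It also commutes with $\theta$, which is generically regular semisimple. In particular the triples have no automorphisms, and $\mathcal P^e$ is an algebraic space locally of finite type.

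**A volume form.** Over $\bar F$, tensoring with the $n$ points of $H$ gives isomorphisms $\mathcal P^e\cong\mathcal P^{e+1}$ over $B$. They are $J$-equivariant over $B^\circ$. On bundles they are the elementary modifications along the eigenlines of $Y_0$.

These isomorphisms and their inverses move any point into the open set $M_n$ where $\mathcal E$ is trivial. To see this, first twist until $H^0(\mathcal E)=0$. Then $H^0(\mathcal E(1))$ embeds in the fibre at $0$, as a proper subspace unless $\mathcal E=\mathcal O(-1)^n$. Modifying along an eigenline outside that subspace raises the degree and keeps $H^0=0$. So we reach $\mathcal O(-1)^n$, and then $\mathcal O^n$.

Hence $\mathcal P^e$ is smooth. The form $\eta_f\wedge df$ over $B^\circ$ is defined over $F$, is preserved by the modifications, and equals $dX$ on $M_n$. It therefore extends to a nowhere vanishing form on $\mathcal P^e$. The associated measure on $\mathcal P^e(F)$ pushes forward to $w(f)\mathbf 1[\operatorname{ind}C_f\mid e]\,|df|$.

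Theorem A and Möbius inversion now give
$$\int_D\Psi(\Phi(X))\,dX=\sum_{e\mid n}\mu(n/e)\int_{\mathcal P^e(F)}\Psi\tag{8}$$
for bounded measurable $\Psi$ of compact support on $B(F)$. The integrals converge by the next paragraph.

**Compactness.** The part of $\mathcal P^e(F)$ over a compact set $\Omega\subset B(F)$ is compact and Hausdorff.

Suppose a sequence has two limits. By semicontinuity there is a nonzero morphism between the two limiting sheaves that is scalar along $H$. They have rank one and equal degree on the same integral curve. So the morphism is an isomorphism, and the limits coincide.

By Serre duality, each sheaf in $\mathcal P^e(F)$ embeds in $\mathcal O_{C_f}(mH)$, for an $m$ depending only on $e$. It is thus a twist of the ideal of a subscheme of fixed length. The relative Hilbert scheme of such subschemes is projective over $B$. Over it, the trivializations along $H$ up to scalars form a $T$-torsor, and $T(F)$ is compact. So the $F$-points of this torsor over $\Omega$ form a compact set, which surjects onto the set in question.

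**Critical points.** Let $c$ be the function on $B$ with $c(\Phi(X))=\operatorname{Trd}(XY)$, given by (1). On $\mathcal P^e$ it equals $\operatorname{tr}(Y_0\,\partial_x\theta(0))$, in any local trivialization extending $\tau$. Let $\tilde{\mathcal P}^e\to\mathcal P^e$ be the $GL_n$-torsor of bases of $\mathcal E_\infty$. Consider
$$\operatorname{ev}=(\theta(\infty),c):\tilde{\mathcal P}^e\to M_n\times\mathbb A^1.$$

Put $\mathfrak g=\mathcal End\,\mathcal E$. The tangent space of $\tilde{\mathcal P}^e$ is $\mathbb H^1$ of the complex
$$\operatorname{ad}\theta:\ \mathfrak g(-[0]-[\infty])\to\mathfrak g(1)(-[0]).$$
The differential of $\operatorname{ev}$ is induced by the map $\dot\theta\mapsto(\dot\theta(\infty),\operatorname{tr}(Y_0\,\partial_x\dot\theta(0)))$. This is a surjection from the second term onto a skyscraper sheaf. Let $\mathcal N$ be its kernel.

The cokernel of $d\operatorname{ev}$ embeds in $\mathbb H^2[\mathfrak g(-[0]-[\infty])\to\mathcal N]$. By Serre duality, this group is dual to the space of global sections commuting with $\theta$ of
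$$\mathcal N^\vee\otimes\Omega^1_{\mathbb P^1}\cong\{u\in\mathfrak g:u(0)\in F\,Y_0\}.$$

Suppose $\operatorname{ev}$ is not a submersion at an $F$-point. By $(*)$, some endomorphism $u$ commuting with $\theta$ has $u(0)=Y_0$. By $(*)$ again, $a(u)=0$. So $\mathcal E$ is a line bundle on $\mathbb P^1_E$. Thus $\mathcal E=E\otimes\mathcal O(j)$ and $\theta=Y_0+xX$ with $X\in E$. If $\theta(\infty)$ is also nilpotent, then $X=0$.

This requires $e\equiv g-1=n(n-3)/2\pmod n$. Exactly one divisor $e_0$ of $n$ satisfies the congruence: $e_0=n$ for odd $n$, and $e_0=n/2$ for even $n$. In both cases
$$\mu(n/e_0)=(-1)^{n-1}.$$
So among the spaces in (8), the only critical point with nilpotent $\theta(\infty)$ is the origin of the chart $M_n\subset\mathcal P^{e_0}$ where $\mathcal E\cong\mathcal O(j)^n$.

**Stationary phase.** Choose a compact open $\Omega\subset B(F)$ containing the images of $U$ and of the valuation ring of $D$. Apply (8) to the function $\Psi_\epsilon$ that vanishes outside $\Omega$ and is given on $\Omega$, by way of (1), by
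$$\Psi_\epsilon(\Phi(X))=h(\chi(X/\epsilon))\,\psi(\operatorname{Trd}(XY)/\epsilon).$$

Remove $U$ from the chart $M_n(F)\subset\mathcal P^{e_0}(F)$. What remains over $\Omega$ of the spaces $\mathcal P^e(F)$ is compact and Hausdorff. It can be partitioned into finitely many compact open sets of the following two kinds.

* On a set of the first kind, $\chi(\theta(\infty))$ stays away from $z^n$. There $\Psi_\epsilon=0$ for small $\epsilon$, because $h$ has compact support.
* Over a set of the second kind, $\tilde{\mathcal P}^e$ has a section and $\operatorname{ev}$ is a submersion. Thicken the section by a compact open subgroup of $GL_n(F)$. The measure then pushes forward to a locally constant, compactly supported density on $M_n(F)\times F$. Its integral against $\psi(c/\epsilon)$ in the last variable vanishes identically for small $\epsilon$.

So for small $\epsilon$ only $U$ contributes to the right side of (8), with coefficient $(-1)^{n-1}$. On the left side, $h(\chi(X/\epsilon))$ is supported in the valuation ring for small $\epsilon$, so the restriction to $\Omega$ has no effect. Substituting $\epsilon X$ for $X$ on both sides proves Theorem E. ∎
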